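# Mean-field critical behavior of the nearest-neighbor random-field Ising model far beyond the upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical point of the nearest-neighbor random-field Ising model on the hypercubic lattice is analyzed by a rigorous renormalization group. For every sufficiently large dimension and sufficiently weak Gaussian disorder, the magnetization vanishes at the critical point and obeys Landau's equation of state, and the susceptibility has Ornstein–Zernike form. This gives $\alpha=0$, $\gamma=1$, $\delta=3$ and $\nu=1/2$. The value $\beta=1/2$ is obtained in a homogeneous field that vanishes like a high power of the distance to the critical point. Rare regions of the disorder are controlled on all length scales.

## I. INTRODUCTION

The random-field Ising model (RFIM) [1] is the simplest magnet in which quenched disorder competes with ferromagnetic order. It does not order for $d\le2$ [2]. For $d\ge3$ it orders at low temperature and weak disorder [3,4], and in fact at every temperature below the pure critical one if the disorder is weak enough [5]. Above the pure critical temperature, correlations decay exponentially for any field [6]. These theorems do not describe the transition itself.

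Perturbation theory predicts the upper critical dimension $d_u=6$ [1,7], beyond which the exponents should be those of mean-field theory [8]. Tasaki's exponent inequalities give $d_u\ge6$ [9]. Ahrens and Hartmann [10] computed exact ground states in $d=5,6,7$ and found values compatible with $\alpha=0$, $\beta=1/2$, $\gamma=1$, $\nu=1/2$ for $d=6,7$. Fytas *et al.* [11] confirmed this in $d=7$ with much larger statistics.

For pure magnets, mean-field behavior has been proved by reflection positivity and random currents [12], by the lace expansion [13] and by random-walk inequalities [14]. A random field of both signs destroys the inputs of these methods. It is also relevant at the pure fixed point in every dimension, however weak it is. To our knowledge, no proof of mean-field exponents has been published for the nearest-neighbor RFIM in any finite dimension. This paper gives one for large $d$ and weak disorder.

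The model has spins $\sigma_x=\pm1$ on $\mathbb Z^d$ and the Hamiltonian
$$
-\mathcal H/T=\frac{b}{2d}\sum_{\langle x,y\rangle}\sigma_x\sigma_y+\sum_x(h_x+H)\sigma_x .\tag{1}
$$
The $h_x$ are independent centered Gaussians of variance $\Delta$, and $H$ is a homogeneous field. We cross the phase boundary by varying $b$ at fixed $\Delta$.

Section II defines the observables and sets up the method. Section III states and proves the theorem. Section IV discusses its scope.

## II. METHOD AND QUANTITIES OF INTEREST

### A. Observables

Let $\mathbb E$ denote the disorder average. The magnetization is $m(b,H)=\mathbb E\langle\sigma_0\rangle$ in the infinite-volume plus state. For $p\in2\pi\mathbb Q^d\cap[-\pi,\pi]^d$, the susceptibility $\chi(p)$ is the linear response at $H=0$ to a field $\lambda\cos(p\cdot x)$:
$$
\mathbb E\langle\sigma_x\rangle=\lambda\chi(p)\cos(p\cdot x)+o(\lambda).\tag{2}
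$$
The specific heat is read off from the pressure $\Phi(b)=\lim N^{-1}\mathbb E\log Z$ of $N$ spins at $H=0$.

### B. Regulated systems

Let $D$ be the transition matrix of simple random walk, and $A=1-D$. A *system with kernel $J$ and source $j$* is a finite set of spins with weight $\exp[\frac12\sigma\cdot J\sigma+(h+j)\cdot\sigma]$. The values outside this set are fixed in $[-1,1]$. We write $F(j)$ for the logarithm of the partition function, $m=\nabla F$ and $\chi=\nabla^2F$. Equation (1) has $J=bD$.

Following the idea of the functional renormalization group [15], we damp the long waves:
$$
J_s=bD-R_s,\qquad R_s=\mu(s)e^{-sA},\qquad \mu(s)=\frac{c}{\max(s,s_*)} .\tag{3}
$$
Here $s_*$ is the first power of two above $d^{c_*}$. We will show that, for *every* source, the averaged magnetization satisfies
$$
m=M(j+Jm),\tag{4}
$$
with a map $M$ that stays close to the sitewise $\tanh$ as $s\to\infty$.

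The constants are chosen in this order: $c$ small, $C_1$ large, $c_*$ small, $P$ large, $d$ large, $t_0$ large, $\Delta_0$ small. The letter $C$ denotes absolute constants, and $C_d$ may depend on $d$.

**Norms.** Let $\mathcal W(s_*)$ be the set of positive weights with $Dw\le(1+s_*^{-2})w$. For $s\ge2s_*$, let $\mathcal W(s)$ be the set of positive weights with $|\log w(x)-\log w(x')|\le|x-x'|_1/s^2$. These classes decrease with $s$.

The $i$th derivative of a map $\rho$ between configurations is an $(i+1)$-linear form. Let $\|\rho\|_{n,s,l}$ be the least $B\ge\sup|\rho_x|$ such that, for $1\le i\le n$ and at every point $y$, this form is bounded by
$$B\,w(z)(1+y_z^2)^{-l}$$
whenever one argument is $\delta_z$, another is bounded in modulus by some $w\in\mathcal W(s)$, and the rest are bounded by 1. Any two arguments may be the distinguished ones. We call $(1+y_z^2)^{-l}$ the damping factor.

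The chain rule produces tree contractions of such forms. Orienting the tree towards $\delta_z$ bounds each contraction by the product of the norms.

An *increment at scale $s$* is an odd map $\rho_s$ that commutes with the lattice symmetries and satisfies
$$
\|\rho_s\|_{3,s,1}\le \epsilon_s:=\begin{cases}s^{-C_1},&s=s_*,\\ (ds)^{-C_1},&s\ge2s_*.\end{cases}\tag{5}
$$
We also require its restriction to constant $y$ to have $C^3$ norm at most $\epsilon_s$ in $(y,b)$. A map is *admissible* if $M=\tanh+\sum\rho_s$, summed over distinct powers of two. Put
$$
\hat M=\sum_xM'(0)_{0x},\qquad r(b)=1-b\hat M .\tag{6}
$$
Then $-2\le r'\le-\frac12$. We start from $M=\tanh$. Before adding an increment at scale $s$, we restrict $b$ to $[1-c,b']$, where $r(b')=-\mu(s)/100$. Since $\epsilon_s\ll\mu(s)$, these intervals are nested.

Two standard facts are used throughout.

- *Interpolation.* A function bounded by $\epsilon$, with $n$th derivative bounded by $B$, has $i$th derivative $O(\epsilon^{1-i/n}B^{i/n})$ on intervals longer than $(\epsilon/B)^{1/n}$.
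- *Hadamard's theorem.* A $C^1$ map of a Banach space with uniformly bounded inverse derivative is a diffeomorphism with Lipschitz inverse.

### C. Stability of the linearized equation

**Lemma 1.** *Let $M$ be admissible and $|b-1|\le c$. Let $J=\hat J-(b-\Xi)A$, where $\hat J$ is a number and $\Xi$ is a convolution of $\ell^1$ norm at most $c$. Suppose $\kappa:=1-\hat J\hat M\in(0,3c]$. Then at every $y$ the operators $1-M'J$ and $1-JM'$ have inverses of norm at most $C/\kappa$ on $\ell^1$ and on $\ell^\infty$. Moreover, with $V=\tanh^2y$ and $\rho=M-\tanh$,*
$$
\|(\rho'(y)-\hat M+1)v\|_1\le c\,(\|Av\|_1+\|Vv\|_1).\tag{7}
$$

The kernels (3) and their convex combinations have this form, because $1-e^{-sA}=A\int_0^se^{-s'A}ds'$.

*Proof.* (a) Let $\Pi$ be a lattice-symmetric convolution with sum $\hat\Pi$. Expand each shift to second order in lattice differences. By symmetry, $\Pi-\hat\Pi$ is a multiple of $A$ plus third differences, with coefficients of total size at most $C\sum|\Pi(z)||z|_1^3$. Since $\|\nabla^3e^{-sA}\|_1\le C\min(1,(d/s)^{3/2})$, integration over $s$ gives
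$$
\|(\Pi-\hat\Pi)v\|_1\le Cd\sum_z|\Pi(z)||z|_1^3\,\|Av\|_1 .\tag{8}
$$

(b) Take $\Pi=\rho_s'(0)$. For $s>s_*$ the constant in (8) is at most $(ds)^C\epsilon_s$.

For $s=s_*$ we must avoid the factor $d$. Taking a Green function as the weight gives
$$|\Pi|\le\epsilon_s\sum_i(1+s_*^{-2})^{-i}D^i .$$
Let $O_i$ be the set of points with $i$ coordinates equal to $\pm1$ and the others zero. Both $\Pi$ and $D^i$ are constant on $O_i$, and $D^i$ has mass at most $i^2/d$ outside it. Subtracting $\sum_i\Pi(O_i)D^i$ from $\Pi$ therefore leaves a kernel with third absolute moment at most $s_*^C\epsilon_s/d$. Apply (8) to this remainder, and use $\|(1-D^i)v\|_1\le i\|Av\|_1$ for the subtracted terms. The resulting constant is $s_*^C\epsilon_s$.

(c) Next consider $\rho_s'(y)-\rho_s'(0)$. Let $Y=(1+s_*^2A)^{-1}$ if $s=s_*$. Otherwise let $Y$ be the probability kernel proportional to $e^{-|z|_1/s^2}$. Then $w=Y|v|\in\mathcal W(s)$. Split $v=v_1+v_2$ with $|v_1|\le w$ and $|v_2|\le\big|(1-Y)|v|\big|$.

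Kato's inequality $A|v|\le|Av|$ and $\sum A|v|=0$ imply $\|A|v|\|_1\le2\|Av\|_1$. Hence $\|(1-Y)|v|\|_1$ is at most $s_*^C\|Av\|_1$ in the first case, and at most $(ds)^C\|Av\|_1$ in the second, by (8). This controls the contribution of $v_2$.

For $v_1$, let $y^\lambda$ be $y$ truncated to $[-\lambda,\lambda]$. Oddness gives $\rho_s''(0)=0$, so
$$
\rho_s'(y)-\rho_s'(0)=\int_0^1(1-\lambda)\rho_s'''(\lambda y^1)(y^1,y^1,\cdot)\,d\lambda+\int_1^\infty\rho_s''(y^\lambda)(\partial_\lambda y^\lambda,\cdot)\,d\lambda .
$$
In the first integral use $2|y^1_zy^1_{z'}|\le(y^1_z)^2+(y^1_{z'})^2$. In the second use the damping factor. The contribution of $v_1$ is at most
$$C\epsilon_s\|Vw\|_1\le C\epsilon_s\big(\|Vv\|_1+\|(1-Y)|v|\|_1\big).$$
Summing over $s$ proves (7) when $C_1$ and $d$ are large.

(d) Put $V_\kappa=V+\kappa(1-V)\ge\max(V,\kappa)$ and $L=1-(1-V_\kappa)D$. If $Lv=f$, summing $|v|\le(1-V_\kappa)D|v|+|f|$ gives $\|V_\kappa D|v|\|_1\le\|f\|_1$. Since $Av=f-V_\kappa Dv$,
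$$
\|Av\|_1+\|V_\kappa v\|_1\le5\|Lv\|_1 .\tag{9}
$$
Furthermore,
$$
L-(1-M'J)=\hat J\big[\rho'-(\hat M-1)(1-V)\big]+\big[1-V_\kappa-M'(b-\Xi)\big]A .
$$
The second bracket has norm $O(c)$. By (7) and (9), the right side has norm $O(c)$ relative to $L$, so a Neumann series bounds $(1-M'J)^{-1}$ on $\ell^1$. The same proof applies to the transpose of $M'$. Duality and the identity $(1-JM')^{-1}=1+J(1-M'J)^{-1}M'$ give the remaining bounds. ∎

### D. Gaussian integration

Let a function $\mathcal V$ of finitely many variables solve the Polchinski equation [16],
$$\dot{\mathcal V}=\tfrac12\operatorname{tr}(K\nabla^2\mathcal V)+\tfrac12\nabla\mathcal V\cdot K\nabla\mathcal V+\text{const},\qquad K\ge0 .$$
Let $v_n$ be the supremum of its $n$th derivative when one argument is $\delta_z$ and the others are bounded by 1. Differentiate the equation $n$ times. The terms with all derivatives on one factor form a drift, so the maximum principle gives, for $n\ge2$,
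$$
v_n\le v_n(0)+C_n\int\|K\|_{\infty\to\infty}\sum_{i=2}^{n}v_i\,v_{n+2-i}.\tag{10}
$$
The same holds with one weighted argument and the weighted norm of $K$. See [17] for related uses of this equation.

## III. RESULTS

**Theorem.** *Fix $n\ge2$. There is $d_0$ such that for each $d\ge d_0$ there is $\Delta_0>0$ with the following property. For each $\Delta\le\Delta_0$ there are $b_c,g_1,g_3>0$ such that, with $\tau=b_c-b$:*

*(i) $m(b,0)=0$ for all $b\le b_c$. As $(\tau,H)\to0$ with $H>0$, and with $H\ge|\tau|^n$ if $\tau<0$,*
$$
H=(g_1+o(1))\,\tau m+(g_3+o(1))\,m^3 .\tag{11}
$$

*(ii) As $\tau\downarrow0$, $\chi(0)\sim1/(g_1\tau)$. Uniformly in $p$ and small $\tau>0$,*
$$
\chi(p)\asymp\frac1{\tau+|p|^2}.\tag{12}
$$

*(iii) There is a quadratic polynomial $\Phi_0$ such that*
$$
\Phi(b)=\Phi_0(\tau)+\frac{g_1^2}{4g_3}\,\tau^2\,\mathbf 1_{\tau<0}+o(\tau^2).\tag{13}
$$

We first construct $M$ on short scales, where the disorder can be ignored, and then on all longer scales. After that we treat the magnetization, the susceptibility and the specific heat.

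### A. Short scales

**Proposition 1.** *Let $\Delta=0$ and let $t\ge2s_*$ be a power of two. The magnetization for the kernel $J_t$ satisfies (4) with an admissible $M$, whose increments have scales $s_*,2s_*,\dots,t$. The norms $\|m\|_{8,t,2}$ and $\|M\|_{8,t,2}$ are at most $t^C$. So are the derivatives up to order four in $(y,b)$ at constant $y$.*

*Proof.* Work on a large torus. Let $J_s^\circ$ be $J_s$ with its diagonal removed if $s\le s_*$, and $J_s$ otherwise. Follow the polygonal path
$$0\to J_1^\circ\to J_2^\circ\to J_4^\circ\to\dots\to J_t^\circ .$$
The change of $M$ up to $J^\circ_{s_*}$ is the first increment, and each later segment gives another. Below, $s$ is the scale of the current increment.

By Hadamard's theorem, (4) defines $M$ as long as $(1+J\chi)^{-1}=1-JM'$ stays bounded. We assume (5) up to some point of the path and improve it there. Continuity on the finite torus then gives (5) along the whole path.

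*The susceptibility.* We have $\chi=M'(1-JM')^{-1}$. Expanding $e^{-A}$ in powers of $D$ shows that $\|J_1^\circ\|_1\le b-\mu(3-e)/e\le1-\mu/11$. At the point $\lambda J_1^\circ$, a Neumann series therefore bounds the weighted norm of $\chi$ by $C/(1-\lambda+\mu)$.

On later segments $\kappa\ge\mu/4$, and the weighted norm of $\chi$ is at most $C/\mu$:

- For $s=s_*$, repeat part (d) of Lemma 1 in $\ell^1(w)$ with $M=\tanh$. Because $Dw\le(1+\kappa/2)w$, inequality (9) persists with a larger constant. Then add $\rho'$, whose weighted norm is much smaller than $\kappa$.
- For $s>s_*$, use Lemma 1. Conjugation by a weight changes $JM'$ by $O(s^{-2})\ll\kappa$.

*Higher derivatives.* Since $\sigma_x^2=1$, the function $F$ solves the Polchinski equation. On the first segment $K=1+J_1^\circ$. On the others $K$ is the difference of two consecutive regulators, which is nonnegative and has norm at most $C\mu$. Thus $\int\|K\|v_2\le C\log s$. Induction in (10) gives the weighted bounds $v_i\le s^C$ for $i\le12$.

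To obtain the damping, write $m_z=\tanh(j_z+X_z)$. Here $X_z=\operatorname{artanh}(m_z|_{j_z=0})$ and $|X_z|\le2$. Every derivative of $m_z$ thus carries a factor $e^{-2|j_z|}$.

Differentiating $M(y)=m(y-JM(y))$ and using $(1+\chi J)^{-1}=1-M'J$ transfers these bounds to $M$. For derivatives in $b$, use
$$\partial_bF=\tfrac12\operatorname{tr}(D\chi)+\tfrac12m\cdot Dm .$$
Writing $D$ as a Fourier integral turns the trace into an average of derivatives along bounded plane waves. So each $b$-derivative costs at most two $j$-derivatives.

*The flow of $M$.* Along the path, $\dot m=\chi\dot Jm+\frac12\nabla\operatorname{tr}(\dot J\chi)$. The first term cancels when (4) is differentiated, leaving
$$
\dot M=\tfrac12(1-M'J)\,\nabla\operatorname{tr}(\dot J\chi).\tag{14}
$$
Using plane waves again, $\|\dot M\|_{3,s,2}$ is at most $s^C$ times the mean modulus of the Fourier transform of $\dot J$.

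For $s=s_*$, $\dot J$ is a Lipschitz function of $D$ with zero diagonal. Since $D^2(0,0)=1/(2d)$, the bound is $s_*^Cd^{-1/2}$. For $s>s_*$ it is
$$s^Ce^{-sA/2}(0,0)\le s^C(1+s/d)^{-d/C}.$$
For small $c_*$ and large $d$, these bounds lie below any prescribed power of $\epsilon_s$. This improves (5), and interpolation gives the $C^3$ bound in $(y,b)$.

All estimates are uniform in the torus and include exponential decay. They pass to $\mathbb Z^d$ along a subsequence. ∎

### B. Long scales

With disorder, no uniform bound on $\chi$ can hold, because rare regions are locally ordered. We use a multiscale analysis in the spirit of [3,18]. Let $t_0$ be a large power of four, $q=\lfloor d/P\rfloor$ and $\omega=1/(2P)$. Define
$$
t_{k+1}=t_k^q,\quad\Lambda_k=t_k^{d/2},\quad\varepsilon_k=\Lambda_k^{-1/10},\quad\eta_k=t_k^{-d^3},\quad S_k=e^{-t_kA/2}.
$$
Put $\ell_0=t_0^3$ and $\ell_k=t_k^{1/2+\omega}$ for $k\ge1$. From now on $J_k,R_k,\mu_k$ refer to $s=t_k$. Let $Q(x,\ell)$ be the cube of radius $\ell$ about $x$. A *$k$-block* is a cell of the grid of mesh $\sqrt{t_k}$.

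Fix a bounded deterministic source $j_0$. A *$k$-source* is
$$j_0+S_k^{1/2}\psi\quad\text{with}\quad\|\psi\|_\infty\le t_k^{-1/4},$$
together with the pinning of any union of $k$-blocks to $+1$. Pinning is the limit $j\to+\infty$, so bounds that are uniform in the source cover it.

Let $m_x^\square$ be the magnetization at $x$ in the system on $Q(x,20\ell_k)$ with kernel $J_k$ and boundary values zero. Put $\bar m_{k,x}=\mathbb E\,m_x^\square$ for $k\ge1$. Let $\bar m_0$ be the magnetization of Proposition 1 with $t=t_0$.

A site $x$ is *good* at level $k$ if the following hold for all $k$-sources. Otherwise it is *bad*.

- **(G1)** For $\ell_k\le \varrho\le19\ell_k$, take the system on $Q(x,\varrho+\ell_k)$. A change of boundary condition changes the probability of each configuration on $Q(x,\varrho)$ by at most a factor $e^{\eta_k}$.
- **(G2)** The derivatives of $m^\square_x$ up to order eight, in directions bounded by 1, are at most $t_k^{C_2P}$. The absolute constant $C_2$ is fixed in Step 3 below.
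- **(G3)** $\big|\sum_{z\in Q(x,\ell_k)}S_k(x,z)(m_z^\square-\bar m_{k,z})\big|\le\varepsilon_k$.

Goodness depends only on the disorder in $Q(x,21\ell_k)$.

Condition (G1) yields a *transfer principle*. In any system containing $Q(x,20\ell_k)$, consider a cumulant of $\sigma_x$ with spins or bonds occupying at most eight sites. If all these sites lie in $Q(x,19\ell_k)$, the cumulant is within $O(\eta_k)$ of its value in the cube. Otherwise it is $O(\eta_k)$, because one of the eighteen intervening annuli contains none of the sites. In particular, if sites are bad with probability at most $\eta_k$, the derivative kernels of $\bar m_k$ are symmetric up to $O(\eta_k)$.

**Proposition 2.** *There are admissible maps $M_k$, defined for $b\in I_k=[1-c,b_k]$, such that $M_{k+1}-M_k$ is an increment at scale $t_{k+1}$ and:*

*(a) $\bar m_k(j)=M_k(j+J_k\bar m_k(j))$ for all $j$.*

*(b) $M_k$ obeys the bounds of Proposition 1 with $t=t_k$.*

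*(c) For every $j_0$, each site is bad with probability at most $\eta_k$.*

*Proof.* For $k=0$, parts (a) and (b) are Proposition 1. That proposition is uniform in the source, so it gives (G2) for every $h$. It also gives
$$|\chi_{xz}|\le\min\big(t_0^Ce^{-|x-z|_1/t_0^2},\;Ce^{-2|j_x+h_x|}\big).$$
Integrate this bound over the fields that pin the inner cube, and over the field exerted by the boundary. This proves (G1) for every $h$. Condition (G3) holds when $h$ is small enough near $x$. We choose $\Delta_0\le1$ so that a site is bad with probability at most $\eta_0^d$.

**Setting of the induction step.** Drop the index $k$, mark level $k+1$ by the subscript $+$, and put $u=t_{k+1}$. Let $b\in I_{k+1}$. We have
$$u^{P/2}\le\Lambda\le u^P,\qquad\varepsilon\le u^{-P/20}.$$
For large $d$, the bounds in (b) and (G2) are less than $u$. The exponents $C$ below are therefore independent of $P$.

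Fix a site and a $(k+1)$-source. Periodize the data around that site on a torus $\mathbb T$ of side about $100\ell_+$, made of whole blocks. This changes only heat-kernel tails. Such tails, and the Gaussian tails below, are stretched exponentials in $t$, far smaller than $\eta_+$. Also $\eta$ is smaller than every fixed power of $|\mathbb T|^{-1}$ that occurs. We call errors of size $\eta^{1/10}$ or less *negligible*.

Let $\Omega$ be the event that fewer than $d$ cubes of radius $50\ell$ cover all bad sites. For $k=0$, let it be the event that there are no bad sites. By independence,
$$\mathbb P(\Omega^c)\le(|\mathbb T|\eta)^d\le\eta^{d/2}\ll\eta_+/|\mathbb T| .$$

Write $J_+-J=S\tilde KS$, where $\tilde K=\mu-\mu_+e^{-(u-t)A}>0$. The new system is the spin marginal of
$$
\exp\big[\tfrac12\sigma\cdot J\sigma+(h+j+S\psi)\cdot\sigma-\tfrac12\psi\cdot\tilde K^{-1}\psi\big].\tag{15}
$$
Given $\sigma$, each $\psi_z$ has mean and variance $O(\mu)$. We may therefore impose $\|\psi\|_\infty\le a:=t^{-1/4}/4$. This changes the weight of each $\sigma$ by a relative error that is a Gaussian tail, and it makes $j+S\psi$ a $k$-source.

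The action of $\psi$ is $U=\frac12\psi\cdot\tilde K^{-1}\psi-F(j+S\psi)$. Its Hessian is $W=\tilde K^{-1}-S\chi S$. Let $\bar W=\tilde K^{-1}-S\bar m'S$ be the deterministic counterpart. By (a),
$$
\bar W^{-1}=\tilde K+\tilde KSGS\tilde K,\qquad G=M'(1-J_+M')^{-1}.\tag{16}
$$
By Lemma 1 this has norm at most $u/4$ on $\ell^1$ and $\ell^\infty$, for every $\psi$. The same holds when $\tilde K$ is replaced by $\lambda\tilde K$ with $0<\lambda\le1$. For small $\lambda$ the matrix is positive, and its antisymmetric part is negligible throughout. By continuity, $\bar W\ge2/u$ as a quadratic form.

Call $z$ *safe* if all sites of $Q(z,2\ell)$ are good. At a safe site, $[S(m-\bar m)]_z$ is at most $2\varepsilon$ for $\|\psi\|_\infty\le2a$, and its second derivative in $\psi$ is $O(u)$. Interpolation gives
$$
\sum_{z'}|W_{zz'}-\bar W_{zz'}|\le C(u\varepsilon)^{1/2}.\tag{17}
$$
Thus $W\ge1/u$ on any set of safe sites.

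Conditionally on all other variables, the variables on a set of safe sites therefore have a strongly log-concave law. By Gaussian concentration for such laws [19], $S^{1/2}\psi$ stays uniformly within $\Lambda^{-1/4}$ of its conditional mean, up to a Gaussian tail. Here we used $\|S^{1/2}(z,\cdot)\|_2^2\le C_d/\Lambda$.

**Step 1: locality away from bad sites.** Put $\tilde\ell=u^{1/2+\omega/2}$ and suppose that all sites of $Q(x,\tilde\ell)$ are good. Take a system with kernel $J_+$ containing this cube, with any further $k$-blocks pinned. We claim that a change of boundary condition alters the probability that the $k$-block of $x$ is all plus by at most a factor $\exp(\eta^{1/3})$.

Freeze $\psi$ outside $Q(x,\tilde\ell/2)$, and compare two choices of the frozen values and of the boundary condition. Run the two reflected Langevin dynamics with the same noise, and let $\xi$ be the difference of their free variables. Use the Combes–Thomas weight [20]
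$$w_z=\max(e^{-\theta|z-x|_\infty},\eta^{1/2}),\qquad\theta=u^{-1/2-\omega/4}.$$
The symmetric part of $wWw^{-1}$ has entries $W_{zz'}\cosh\log(w_z/w_{z'})$. Its free rows differ from those of $W$ by at most $\theta^2t^C\ll1/u$ in $\ell^1$:

- The rows of $S\chi S$ have norm at most $t^C$, by (17) and Lemma 1. Their entries are $O(\eta)$ beyond distance $25\ell\le25t^3$.
- For $\tilde K^{-1}=\mu^{-1}\sum_i(\mu_+/\mu)^ie^{-i(u-t)A}$, the claim follows from the exponential moments of the walk.

Reflection at the faces of a cube can only decrease $\|w\xi\|_2$. The frozen variables have weight $\eta^{1/2}$, and the boundary condition changes the drift by $O(\eta)$. Hence the time derivative of $\|w\xi\|_2$ is at most
$$-\|w\xi\|_2/(2u)+u^C|\mathbb T|\eta^{1/2}.$$
The two stationary laws can therefore be coupled so that $|S\xi|\le\eta^{2/5}$ on $Q(x,20\ell)$ almost surely. Given $\psi$, (G1) shows that the logarithm of the block probability changes by at most $C|\mathbb T|\eta^{2/5}$. This proves the claim.

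**Step 2: proof of (G1) on $\Omega$.** Cut $J_+$ off at range $\tilde\ell/2$, which removes only a heat-kernel tail. Take an annulus of thickness $5\tilde\ell$ without bad sites. Let $Z(\sigma',\sigma'')$ be its partition function, given the spins inside and outside it.

Pin a middle layer of thickness $\tilde\ell$, one $k$-block at a time. The pinned partition function factorizes. Its ratio to $Z$ is a product of the probabilities of Step 1. Consequently
$$Z(\sigma',\sigma'')=Z_1(\sigma')Z_2(\sigma'')\exp O(\eta^{1/4}).$$

On $\Omega$, every annulus of thickness $\ell_+\gg\tilde\ell$ contains $d$ such annuli, separated by gaps of width $\tilde\ell$. Their partition functions compose as positive kernels. By Birkhoff's theorem [21], a kernel whose logarithmic cross-ratios are at most $\epsilon$ contracts the projective metric by the factor $\tanh(\epsilon/4)$. The composition therefore has logarithmic cross-ratios at most $(C\eta^{1/4})^d\ll\eta^q=\eta_+$. This is (G1).

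**Step 3: proof of (G2) on $\Omega$.** Let $B$ be the set of sites within $100\ell$ of a bad site. For $k\ge1$ we have $|B|\le C_d\ell^d\le u^2\Lambda$, and for $k=0$ the set is empty.

By the transfer principle, the derivatives of $F$ up to order nine are $O(u)$ if the argument $\delta_z$ lies at a good site. If $z$ is bad, cumulants involving a site outside $B$ are negligible, so these derivatives are $O(|B|^8)$.

Write $\psi=(\psi_B,\zeta)$ and $X=(j,\psi_B)$, and put $\Psi(X)=\log\int e^{-U}d\zeta$. We show that the derivatives of $\Psi$ of orders two to nine have norm at most $(u+|B|)^C$. Fix $X_0$. Let $\pi$ be the conditional law of $\zeta$, let $\zeta_*$ be its mean, and let $W_*$ be the Hessian in $\zeta$ at $\zeta_*$.

*A bound on $W_*^{-1}$.* The inverse of the restriction of $\bar W$ to $B^c$ sends $f$ to $\bar W^{-1}(f+f_B)$. Here $f_B$ is supported on $B$ and is chosen to make the result vanish there. The quadratic-form bounds on $\bar W$ give $\|f_B\|_2\le u^2|B|^{1/2}\|f\|_\infty$. By (16), outside $B$ the vector $\bar W^{-1}f_B$ is bounded by
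$$u\|Sf_B\|_\infty\le C_du\Lambda^{-1/2}\|f_B\|_2 .$$
With (17), this gives $\|W_*^{-1}\|_{\infty\to\infty}\le u^5$.

*A cutoff.* Put $\tilde\zeta=\zeta-\zeta_*$ and $\varphi=S\tilde\zeta$. Then
$$-U=-\tfrac12\tilde\zeta\cdot W_*\tilde\zeta+(\text{affine in }\tilde\zeta)+\mathcal V(X,\tilde\zeta).$$
Here $\mathcal V$ consists of $F$, minus its quadratic Taylor polynomial in $\varphi$ at $X_0$, and of the terms of $-\frac12\psi\cdot\tilde K^{-1}\psi$ that contain $X-X_0$.

In $\mathcal V$, replace $\varphi$ by $S^{1/2}\vartheta(S^{1/2}\tilde\zeta)$. The sitewise function $\vartheta$ is the identity on $[-u^{-7},u^{-7}]$, is bounded by $2u^{-7}$, and satisfies $|\vartheta^{(i)}|\le Cu^{7(i-1)}$. The argument of $F$ is now a $k$-source for every $\zeta$, and we drop the constraint on $\zeta$.

At $X_0$, all derivatives of the modified $\mathcal V$ of orders two to nine are at most $(u+|B|)^C$. Its Hessian in $\zeta$ is $O(u^{-6})$, because the sites outside $B$ are safe and the Taylor remainder is cubic.

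Integrate over $\zeta$ by the Polchinski flow with $K=W_*^{-1}$, run for unit time. In (10) the suprema are taken over $\zeta$ only. Since $u^5u^{-6}\ll1$, the Hessian in $\zeta$ at most doubles. Order the other derivatives by their degree, and then by the number of $X$-arguments. Each obeys a linear inequality with a bounded coefficient, whose source is polynomial in the earlier ones. This gives the claimed bounds for the modified integral.

*Removal of the cutoff.* Let $\tilde\pi$ be the modified law, which is still log-concave. Put
$$\mathcal N=\max\big(2\|\tilde\zeta\|_\infty/a,\;u^7\|S^{1/2}\tilde\zeta\|_\infty\big).$$
The two integrands agree on $\{\mathcal N\le1\}$. Also $\pi(\mathcal N>\frac12)\le\eta$. For the second entry of $\mathcal N$ this is the concentration noted above. For the first, it holds because $\zeta$ has mean and variance $O(\mu)$ given $\sigma$ and $\psi_B$.

By Prékopa's theorem, $\log\tilde\pi(\mathcal N\le\lambda)$ is concave in $\lambda$. It increases by $O(\eta)$ between $\frac12$ and 1, hence by $O(\eta^{1/2})$ between 1 and $\eta^{-1/2}$. Beyond $\eta^{-1/2}$ only a Gaussian tail remains. So $\tilde\pi(\mathcal N>1)=O(\eta^{1/2})$.

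The derivatives of both integrals are polynomials in moments of variables bounded by $|\mathbb T|^C(1+\|\zeta\|_\infty)$. They therefore differ negligibly.

*Integration over $\psi_B$.* A derivative of the new magnetization of order at most eight is a sum of cumulants, under the law of $\psi_B$, of $j$-derivatives of $\Psi$. One entry contains $\partial_{j_x}$ and is bounded. Each other entry oscillates by at most $|B|$ times a norm of order between two and nine. This gives the bound $(u+|B|)^C\le\frac12u^{C_2P}$, and the transfer principle yields (G2).

If there are no bad sites, the bound is $u^C$. The complementary event contributes negligibly to expectations. So the *averaged* derivatives are at most $u^C$, for every deterministic source. As in Proposition 1, this includes derivatives in $(j,b)$ up to order four.

**Step 4: proof of (G3).** The free energy $F_+$ on $\mathbb T$ is Lipschitz in $h$ with constant $|\mathbb T|^{1/2}\le\Lambda_+^{0.55}$. By Gaussian concentration, $|F_+-\mathbb EF_+|>\Lambda_+^{0.7}$ has probability at most $2\exp(-\Lambda_+^{0.3}/2)$.

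Approximate $S_+^{1/2}\psi$ by Taylor polynomials of degree $30d$ on cubes of side $u^{0.45}$. This gives a net of the $(k+1)$-sources, pinning patterns included, with precision $|\mathbb T|^{-1}$ and at most $\exp(\Lambda_+^{1/4})$ elements.

Let $f=\Lambda_+S_+(x,\cdot)$ and $\lambda=\Lambda_+^{-0.15}$. A union bound controls $F_+-\mathbb EF_+$ at $j$ and $j\pm\lambda f$, for all $(k+1)$-sources $j$ at once. By Step 3, the second derivative of $\mathbb EF_+$ along $f$ is at most $u^C\Lambda_+$. Convexity gives
$$
|f\cdot(m_+-\mathbb Em_+)|\le\lambda u^C\Lambda_++C\Lambda_+^{0.7}/\lambda\ll\Lambda_+^{0.9}.
$$
With Step 2 and the transfer principle, this is (G3). Part (c) is proved.

**Step 5: the new equation of state.** Define the error of the old equation by
$$E(j)=\bar m_+(j)-M\big(j+J_+\bar m_+(j)\big).$$

*The error is small.* Suppose there are no bad sites, and let $\psi_*$ be the mean of $\psi$. By (15), $\psi_*=\tilde KSm_+$ up to negligible terms. By concentration, $m_+=m(j+S\psi_*)+O(u\Lambda^{-1/4})$. Then (G3) gives
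$$\tilde K^{-1}\psi_*-S\bar m(j+S\psi_*)=O(u\varepsilon).$$
The left side is a deterministic function of $\psi_*$ with Jacobian $\bar W$. By (16) and Hadamard's theorem it has a unique zero $\bar\psi$, and $\psi_*=\bar\psi+O(u^C\varepsilon)$.

Averaging gives $\mathbb Em_+=m^\flat+O(u^C\varepsilon)$, where $m^\flat=\bar m(j+S\bar\psi)$. Since $S\bar\psi=(J_+-J)m^\flat$, part (a) gives $m^\flat=M(j+J_+m^\flat)$. The decay and damping in (b) let us undo the periodization. Thus $\sup|E|\le u^C\varepsilon$.

*Its derivatives are bounded.* The derivative kernels of $\bar m_+$ are nearly symmetric, and their range $20\ell_+$ is much smaller than $u^2/d$. An entry with index $z$ is $O(e^{-|j_z|})$. Combining this with Step 3 supplies the damping factor at the cost of a power of $d\log u$. Hence $\|E\|_{8,u,2}\le u^C$, even with the weights squared.

*Its derivatives are small.* Interpolation gives $\|E'\|_{\infty\to\infty}\le u^C\varepsilon^{1/2}$. For the $\ell^1$ norm we use symmetry. By (a),
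$$M'-M'^{T}=(1-M'J)(\bar m'-\bar m'^{T})(1-JM'^{T}).$$
This holds at every $y$, since $y\mapsto y-JM(y)$ is injective by Hadamard's theorem. So $M'$ and $G$ are symmetric up to negligible terms, as is $\bar m_+'$. The identity
$$E'=(1-M'J_+)(\bar m_+'-G)$$
and Lemma 1 now give $\|E'\|_{1\to1}\le u^C\varepsilon^{1/2}$.

A second interpolation bounds the derivatives up to order three by $u^C\varepsilon^{1/4}$, without weights or damping. The Cauchy–Schwarz inequality with the previous paragraph gives $\|E\|_{3,u,1}\le u^C\varepsilon^{1/8}$.

Finally, let $M_+(y)$ be the fixed point of the contraction
$$m\mapsto M(y)+E(y-J_+m).$$
Then (a) holds exactly at level $k+1$, and the chain rule gives (b). The difference $M_+(y)-M(y)=E(y-J_+M_+(y))$ is odd, respects the lattice symmetries, and satisfies (5) for large $P$. Its $C^3$ bound in $(y,b)$ follows by interpolation. ∎

### C. Critical point and magnetization

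It remains to remove the regulator. The variance estimate in the next proof combines the FKG and Gaussian Poincaré inequalities, in the spirit of [22].

**Lemma 2.** *Let $k\ge1$, $b\in I_k$, and let $j$ be periodic. The averaged magnetization $m_x$ of the model (1) in the field $j+H$ satisfies, for $H_1\ge1$,*
$$
\int_{-H_1}^{H_1}\big|m_x-M_{k,x}(j+H+bDm)\big|\,dH\le C_jH_1\,t_{k+1}^C\Lambda_k^{-1/4}.\tag{18}
$$

*Proof.* Work on a large torus and drop the index $k$. Put $f=S(x,\cdot)/S(0,0)$, so that $0\le f\le1$ and $\|f\|_1\ge\Lambda/C_d$. Let $\Gamma=\log\langle e^{\lambda f\cdot\sigma}\rangle$ with $\lambda>0$.

By FKG, $\mathbb E\Gamma\le\lambda f\cdot m(H+\lambda)$ and $0\le\partial\Gamma/\partial h_z\le2$. The Poincaré inequality then gives $\operatorname{Var}\Gamma\le2\Delta\,\partial_H\mathbb E\Gamma$. Hence
$$\int\operatorname{Var}\Gamma\,dH\le4\Delta\lambda\|f\|_1 .$$
Markov's inequality gives $\langle(f\cdot\sigma-\Gamma/\lambda)_+\rangle\le1/\lambda$. Also, the first absolute moment of a centered variable is twice the mean of its positive part. Taking $\lambda=\Lambda^{-1/3}$, we get
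$$\int_{-H_1}^{H_1}\mathbb E\big\langle|S(\sigma-m)|_x\big\rangle\,dH\le C_dH_1\Lambda^{-1/3}.$$

Now use (15) with $\tilde K=\mu$, whose spin marginal is (1). Near $x$, the field $S\psi$ is within $\Lambda^{-1/4}$ of $R\sigma$, up to a Gaussian tail. The supremum of $|R(\sigma-m)|$ over $Q(x,20\ell)$ is at most $C_d\Lambda^{-1}\sum_{z\in Q(x,21\ell)}|S(\sigma-m)|_z$, up to a heat-kernel tail. Here $\ell^d/\Lambda\le t_{k+1}$.

By (G1), (G2) and (c), $m_x$ therefore equals $\bar m_x(j+H+Rm)$ up to an error that obeys (18). Apply (a), and sum the errors over one period. The torus magnetizations converge to $m$ for almost every $H$. ∎

Define $b_c=\lim b_k$. For $b\in[1-c,b_c]$ the maps $M_k$ converge to an admissible $M_\infty$. Let $r_k$ be the function (6) for $M_k$. The choice of the intervals and (5) give
$$
r_\infty(b_c)=0,\qquad|r_k(b_c)|\le Ct_{k+1}^{-C_1},\qquad b_{k+1}-b_c\ge\mu_{k+1}/300 .
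$$
For $\tau\ge0$ take $k=\infty$. For $\tau<0$ take the $k$ with $b_{k+1}<b\le b_k$. Then $r_k(b_c)=o(\tau)$. By the choice of $P$, the quantity $t_{k+1}^C\Lambda_k^{-1/4}$ is at most $|\tau|^{8n}$.

For constant $y$, put $\Theta(y)=y-bM_k(y,b)$. This function is odd. Since $M_k$ is $C^3$-close to $\tanh$, we have $\Theta'''>0$ on $[0,\frac12]$ and $\Theta'>0$ on $[\frac12,\infty)$. For $H>0$, the equation $\Theta(y)=H$ thus has a unique positive root $y_k(H)$, which increases with $H$.

The increments are summable in $C^3$. As $(y,\tau)\to0$, this gives
$$
\Theta(y)=(a_1+o(1))\tau y+(a_3+o(1))y^3,\tag{19}
$$
with $a_1=-r_\infty'(b_c)>0$ and $a_3=-b_c\,\partial_y^3M_\infty(0,b_c)/6>0$.

The function $y(H)=H+bm(b,H)$ is increasing, and it is nonnegative for $H\ge0$.

- If $\tau\ge0$, Lemma 2 gives $y(H)=y_\infty(H)$ for almost every $H>0$, hence for all $H>0$. Since $r_\infty\ge0$, it follows that $m(b,0)=0$. For $b<1-c$, Dobrushin's criterion gives the same conclusion.
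- If $\tau<0$, put $\lambda=C|\tau|^{4n}$. By (18), every interval of length $\lambda$ in $[0,1]$ contains a point with $|\Theta(y(H))-H|\le\lambda$. Monotonicity then gives $y_k(H-2\lambda)\le y(H)\le y_k(H+2\lambda)$ for $3\lambda\le H\le\frac12$.

In the region of part (i) we have $H=o(y)$, and so $y=(b_c+o(1))m$. For $\tau<0$ we also have $\lambda=o(|\tau|y)$. Equation (19) thus proves (11), with $g_1=a_1b_c$ and $g_3=a_3b_c^3$.

In particular, $m(b_c,H)\sim(H/g_3)^{1/3}$. For $\tau<0$ and $|\tau|^n\le H\ll|\tau|^{3/2}$,
$$m\sim(g_1|\tau|/g_3)^{1/2}.$$
The spontaneous magnetization is at most this large, so it has no jump at $b_c$.

### D. Susceptibility

For $\tau>0$, Lemma 1 applies to $M_\infty$ with $J=bD$ and $\kappa=r_\infty$. By Hadamard's theorem, the equation $m=M_\infty(j+bDm)$ has a unique periodic solution, which depends smoothly on the periodic source $j$. By Lemma 2 and monotonicity in $H$, this solution is the true averaged magnetization.

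Let $\hat M(p)$ and $\hat A(p)$ be the Fourier transforms of $M_\infty'(0)$ and $A$. Differentiation at $j=0$ gives
$$
\chi(p)=\frac{\hat M(p)}{r_\infty+b\hat A(p)\hat M(p)+b[\hat M(0)-\hat M(p)]}.
$$
Inequality (7) at $y=0$ bounds the multiplier: $|\hat M(p)-\hat M(0)|\le c\hat A(p)$. Moreover $\hat A(p)\asymp|p|^2$, $r_\infty\sim a_1\tau$ and $\hat M(0)\to1/b_c$. This proves part (ii).

### E. Specific heat

Integrating from infinite field gives
$$\Phi=\frac b2+\int_0^\infty(1-m)\,dH .$$
Both $1-m$ and $1-M_k$ decay exponentially in their field arguments, uniformly in $k$. For $M_k$ this follows from Proposition 2(a).

Replace $m$ by $M_k(y_k(H))$. This is exact for $\tau\ge0$. For $\tau<0$ it costs $o(\tau^2)$, by the comparison of Sec. III C with $H_1=C\log(1/|\tau|)$. Substituting $H=\Theta(y)$ gives
$$
\Phi=\int_0^\infty(1-M_k)\,dy+\int_0^{y_k(0+)}M_k\Theta'\,dy+o(\tau^2).
$$

Interpolate between the exponential decay of the increments and their $C^3$ bounds. This shows that their integrals over $y$ are summable in $C^2$ as functions of $b$. The first term is therefore $\Phi_0(\tau)+o(\tau^2)$, with the same polynomial on both sides of $b_c$. The second term vanishes for $\tau\ge0$. For $\tau<0$, Eq. (19) evaluates it as $(1+o(1))g_1^2\tau^2/(4g_3)$. This proves part (iii) and completes the proof of the theorem. ∎

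## IV. CONCLUSIONS

We have proved Landau's equation of state at the critical point of the nearest-neighbor RFIM, at fixed dimension and fixed nonzero disorder. Equation (12) gives a correlation length of order $\tau^{-1/2}$ and no anomalous dimension. Equation (13) is the finite jump of the specific heat, in integrated form. Table I compares the exponents with the numerical estimates. They satisfy $\alpha+2\beta+\gamma=2$.

**Table I.** Critical exponents above six dimensions.

| | $d=7$, Ref. [10] | $d=7$, Ref. [11] | Theorem, $d\ge d_0$ |
|---|---|---|---|
| $\alpha$ | 0 | consistent with 0 | 0 |
| $\beta$ | 0.50(3) | | 1/2, in the sense of (11) |
| $\gamma$ | 1.06(7) | | 1 |
| $\delta$ | | | 3 |
| $\nu$ | 0.49(2) | 0.516(18) | 1/2 |

The result has three limits.

1. We have not computed $d_0$. The estimates lose fixed powers of the scale, so they do not reach $d=6$ or $7$.
2. The disorder is weak compared with the temperature. The zero-temperature end of the phase boundary, studied in [10,11], is expected to lie in the same universality class but is not covered.
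3. For $b>b_c$ the equation of state is proved only for $H\ge|\tau|^n$. At $H=0$ we obtain the upper bound of order $|\tau|^{1/2}$ on the magnetization. The matching lower bound would need an additional contour argument and is not proved here.
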